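\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\les}{\lesssim}
\newcommand{\wt}{\widetilde}
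\numberwithin{equation}{section}

\title[Global stability of congestion shocks]{Global stability of planar shocks for the two-dimensional Euler equations with a maximal density constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Euler equations with a maximal density constraint admit planar shocks across which a gas is compacted into an incompressible fluid. We prove that in two dimensions these shocks are nonlinearly asymptotically stable, whatever their strength. Small perturbations on both sides lead to a unique global piecewise Lipschitz solution, and for localized data the front returns to its original position at an algebraic rate. The full Rankine--Hugoniot conditions are imposed, and there is no viscosity, damping or symmetry. The curved shock leaves behind a wake whose vorticity does not decay. The proof shows that the front obeys a structurally damped wave equation, forced quadratically by this wake, and solves the coupled system by a fixed-point argument on the whole time axis.
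\end{abstract}

\maketitle

\section{Introduction}

\subsection{The constrained Euler equations}
An inviscid gas whose density cannot exceed $1$ is described by the free--congested, or hard congestion, Euler system
\begin{equation}\label{system}
\begin{cases}
\p_t\rho+\dv(\rho u)=0,\\
\p_t(\rho u)+\dv(\rho u\otimes u)+\na\big(P(\rho)+\Pi\big)=0,\\
0\le\rho\le 1,\quad \Pi\ge 0,\quad (1-\rho)\Pi=0.
\end{cases}
\end{equation}
The space variable is $(x,y)\in\R^2$. The pressure law $P$ is smooth on $(0,1]$, and either $P'>0$ or $P\equiv0$. Where $\rho<1$ the flow is compressible. Where $\rho=1$ it is incompressible, with Lagrange multiplier $\Pi$. The system arises in two-phase flows \cite{BBCR}, in collective motion \cite{DHN}, and for shallow water under a roof \cite{GPSW}. See \cite{Perrin} for a survey.

Consider a planar shock that compacts a gas of density $\theta\in(0,1)$. After a Galilean transformation and a rescaling of time, which multiplies $P$ by a constant, it is stationary with unit mass flux:
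\begin{equation}\label{planar}
(\rho,u,\Pi)=\begin{cases}(\theta,-\theta^{-1}e_2,0),&y>0,\\ (1,-e_2,\Pi_*),&y<0,\end{cases}
\qquad \Pi_*=b+P(\theta)-P(1),\quad b=\frac1\theta-1 .
\end{equation}
We assume that the constraint is active and that the incoming gas is supersonic:
\begin{equation}\label{Lax}
\Pi_*>0,\qquad P'(\theta)<\theta^{-2}.
\end{equation}
For convex $P$ the first condition implies the second. For $P\equiv0$ both hold for every $\theta$.

We perturb the shock into a graph $\Sigma_t=\{y=\eta(t,x)\}$, with congested region $\Omega_t=\{y<\eta\}$ and free region $\Omega_t^+=\{y>\eta\}$. In $\Omega_t$ we write $u=v-e_2$ and $\Pi=\Pi_*+q$, so that
\begin{equation}\label{Euler}
\p_tv+u\cdot\na v+\na q=0,\qquad \dv v=0\quad\text{in }\Omega_t.
\end{equation}
Let $(\varrho,U)$ be the density and velocity in $\Omega_t^+$, and let $N=(-\eta_x,1)$. The Rankine--Hugoniot conditions on $\Sigma_t$ are
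\begin{equation}\label{RH0}
j:=\varrho(\eta_t-U\cdot N)=\eta_t-u\cdot N,\qquad j(u-U)=\big(P(1)+\Pi-P(\varrho)\big)N.
\end{equation}
Solving for the downstream state, we can rewrite them as
\begin{equation}\label{RH}
v=V:=U+e_2+\Big(\frac1\varrho-1\Big)\frac{jN}{|N|^2},\qquad
q=\Psi:=P(\varrho)-P(\theta)-b+\Big(\frac1\varrho-1\Big)\frac{j^2}{|N|^2}.
\end{equation}
A curved shock creates vorticity \cite{Hayes}. As we check in Lemma \ref{lemm:balance}, the flux of $\omega=\p_xv_2-\p_yv_1$ into $\Omega_t$ is
\begin{equation}\label{Gamma}
j\omega\vert_{\Sigma_t}=\Gamma:=\p_x\Big((1+\eta_t)V_2-\Psi-\frac12|V|^2\Big)-\p_t\big(V_1+\eta_xV_2\big).
\end{equation}
Since $V_1+\eta_xV_2=U_1+\eta_x(U_2+1)$, the flux $\Gamma$ does not involve $\eta_{tt}$.

\subsection{Main result}
The linear theory of corrugated shocks goes back to D'yakov \cite{Dyakov}. For hyperbolic systems, Majda \cite{Majda1,Majda2} proved that uniformly stable multidimensional shocks persist for a short time, and he raised the question of global solutions containing shocks \cite{Majda3}. Ginsberg and Rodnianski \cite{GR} constructed such solutions in three dimensions, near a decaying $N$-wave. They work with potential flow and the corresponding jump conditions, so that no vorticity is produced. Global stability of planar shocks is known in the presence of viscosity, see for instance \cite{HuangXu}; for uniqueness and stability among vanishing viscosity limits, see \cite{CCVW}. For the inviscid equations with the physical jump conditions, we are not aware of a proof that a perturbed planar shock remains a regular front for all time.

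For \eqref{system}, most of the theory is one-dimensional. Weak solutions were obtained in \cite{Berthelin1,Perrin2}, and the approximation by singular pressure laws was justified in \cite{BianchiniPerrin}. Weak solutions in several dimensions were studied in \cite{Berthelin2} for a pressureless model and in \cite{LionsMasmoudi} with viscosity. These constructions do not describe the interface between the two phases. The closest results to ours are those of Dalibard and Perrin \cite{DP1,DP2}, who proved the stability of partially congested traveling fronts for one-dimensional viscous models. In two dimensions, Iguchi and Lannes \cite{IguchiLannes} derived local a priori estimates for the contact line of a partially immersed body in irrotational shallow water.

In this paper we prove that \eqref{planar} is {\it globally stable in two dimensions}. We first describe the gas ahead of the shock. It enters the front supersonically and is therefore determined by its own data. Set $\sU=(\varrho-\theta,U+\theta^{-1}e_2)$, and let its initial value $\sU_0$ be small in $H^5(\R^2)$ and supported in the ball of radius $R$ about the origin. Put $c=\sqrt{P'(\theta)}$, $2\kappa=\theta^{-1}-c>0$ and $T_0=(R+2)/\kappa$. By the classical theory \cite{Majda3} (by characteristics if $P\equiv 0$), the unconstrained equations have a solution on $[0,T_0+1]\times\R^2$ with $\|\sU\|_{C^2}\le C\|\sU_0\|_{H^5}$. Moreover, $\sU(t)$ is supported in the ball of radius $R+ct$ about $(0,-t/\theta)$. For $t\ge T_0$ this ball lies in $\{y\le-2-\kappa t\}$. Cutting $\sU$ off between the times $T_0$ and $T_0+1$, we obtain a compactly supported $C^2$ function on $[0,\infty)\times\R^2$ such that $(\varrho,U)$ solves the gas equations in $\{y>-2-\kappa t\}$ for all time. Our fronts will stay in this region, and $\sU$ is regarded as given from now on.

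For functions of $(t,x)$ we write $\na=(\p_t,\p_x)$, and we put $Q=(0,\infty)\times\R$. For $v$ and $q$, the symbol $\na$ denotes the spatial gradient. H\"older norms include the supremum norm.

\begin{defi}\label{defi:front}
A regular front on $[0,T]$ is a solution $(\eta,v,q)$ of \eqref{Euler} and \eqref{RH} such that $\na\eta$ and $v$ are bounded and Lipschitz in space and time, $\na^2\eta\in L^2((0,T)\times\R)$, and $\na v$, $\na q$ are bounded in $L^2\cap L^\infty(\Omega_t)$ for $t\in[0,T]$.
\end{defi}

The initial data are $(\eta,\eta_t,v)\vert_{t=0}=(\eta_0,\eta_1,v_0)$, and we write $\omega_0=\curl v_0$. We call the data {\it compatible} if $\dv v_0=0$ in $\Omega_0$, and $v_0=V$ and $j\omega_0=\Gamma$ on $\Sigma_0$.

\begin{theo}\label{theo:main}
Let $\theta\in(0,1)$ satisfy \eqref{Lax}, and let $R>0$, $\alpha\in(0,1)$ and $p\in(1,2)$. There are positive constants $\delta_0$, $\gamma$ and $C$ with the following property. Assume that the data are compatible and
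\begin{equation}\label{data}
\|\eta_0\|_{L^\infty}+\|(\p_x\eta_0,\eta_1)\|_{W^{1,p}\cap C^{1,\alpha}}+\|v_0\|_{C^{1,\alpha}(\Omega_0)}+\|\omega_0\|_{L^p(\Omega_0)}+\|\sU_0\|_{H^5}\le\delta\le\delta_0 .
\end{equation}
1) For every $T>0$ there is a unique regular front on $[0,T]$ with these data. The resulting global solution satisfies
\begin{equation}\label{main:bound}
\|\na^2\eta\|_{L^p(Q)}+\|\na^2\eta\|_{L^\infty_tC^\alpha_x}+\|(v,q)\|_{L^\infty}+\sup_{t\ge0}\|\omega(t)\|_{L^p\cap L^\infty(\Omega_t)}\le C\delta .
\end{equation}
We have $\Pi>0$ in $\Omega_t$, and together with $(\varrho,U)$ the front defines a global weak solution of \eqref{system}.

\noindent 2) For all $t\ge0$,
\begin{equation}\label{main:decay}
\|\na\eta(t)\|_{W^{1,\infty}(\R)}+\sup_{0\le\eta(t,x)-y\le t/2}\big(|v|+|\omega|\big)(t,x,y)\le C\delta(1+t)^{-\gamma}.
\end{equation}
3) If in addition $p<4/3$ and $\|\eta_0\|_{L^p}+\|v_0\|_{L^p(\Omega_0)}\le\delta$, then $\|\eta(t)\|_{L^\infty}\le C\delta(1+t)^{-\gamma}$.
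\end{theo}

All three parts apply when $\eta_0=\eta_1=0$ and $v_0$, $\sU_0$ are small, smooth and compactly supported on their respective sides, with $\dv v_0=0$. Any small $\eta_0\in C_c^\infty$ also occurs. Indeed, for $\eta_1=0$ and $\sU_0=0$, compatibility only prescribes the first two normal derivatives of a stream function that vanishes on $\Sigma_0$. Uniqueness holds among all regular fronts, small or not.

\begin{rema}
The restriction on the depth in \eqref{main:decay} cannot be removed, because $\|\omega(t)\|_{L^\infty}$ is nondecreasing. The exponent $\gamma$ is not optimized. The proof uses that the dimension is two and that the downstream phase is incompressible. It does not apply when sound waves can steepen behind the shock, so the corresponding question for an ordinary gas is not settled here.
\end{rema}

\subsection{The method of proof}
Given $\eta$ and $\omega$, the Cauchy--Pompeiu formula produces a function $W$ on the whole plane. The condition $v=V$ on $\Sigma_t$ amounts to the vanishing of $W$ ahead of the front. Applying $\p_t-\p_y$ to this condition removes the linear contribution of the wake. What remains is
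\begin{equation}\label{intro:L}
L\eta:=\eta_{tt}+2|D_x|\eta_t-\theta^{-1}\eta_{xx}=\cR,
\end{equation}
where $\cR$ is quadratic, apart from a compactly supported input from $\sU$. Since
\begin{equation}\label{factor}
L=(\p_t+\lambda|D_x|)(\p_t+\bar\lambda|D_x|),\qquad\lambda=1+i\sqrt b,
\end{equation}
the front has the maximal regularity of a parabolic equation. Thus $\cR$ can be treated as a source, although it contains $\na^2\eta$. The technique of handling a small quasilinear interface equation as a semilinear one, with the remainder written as an integral over depth, is that of Nguyen \cite{Nguyen} for the Muskat problem.

The main difficulty is that the depth integral here involves the wake, which does not decay and whose H\"older norms are not uniformly bounded in time. We use that each particle crosses each depth once. The $L^p(Q)$ norm of $\omega$ at a fixed depth is therefore controlled by that of $\na^2\eta$. This alone leaves the depth integral logarithmically divergent at both ends. The divergence is removed by a second fixed-depth estimate, for the velocity, together with H\"older continuity in a layer of bounded depth. We then apply Schauder's theorem, as Yudovich \cite{Yudovich} did for the Euler equations with a fixed inflow boundary.

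Section \ref{sec:prelim} contains estimates for Cauchy integrals and for $L$. In Section \ref{sec:flow} we derive \eqref{intro:L} and bound the remainder. Theorem \ref{theo:main} is proved in Section \ref{sec:proof}. Implicit constants depend only on $\theta$, $P$, $R$, $\alpha$, $p$ and on the exponents in the estimate. The exponent $\gamma>0$ may decrease from line to line.

\section{A review of Cauchy integrals and damped waves}\label{sec:prelim}

\subsection{Cauchy integrals on a graph}
Time is frozen in this subsection, and $\|\eta_x\|_{L^\infty}$ is assumed small. We identify $\R^2$ with $\mathbb C$ and set $Z(x)=x+i\eta(x)$. The point $z=Z(x)-ir\in\Omega$ has {\it depth} $r$. Functions on $\Omega$ are also written $f(x,r)$, and the area element is $dx\,dr$. Define
\[
\cC f(\zeta)=\frac1{2\pi i}\int_\R\frac{f(x)\,dx}{Z(x)-\zeta},\qquad
\cK f(\zeta)=\frac1{2\pi i}\int_\Omega\frac{f(z)}{\zeta-z},\qquad
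\cS f(\zeta)=\frac1{2\pi i}\int_\Omega\frac{f(z)}{(\zeta-z)^2},
\]
the last one for $\zeta\in\Omega^+$. We write $\cC_r^{(k)}f(x)=(\cC f)^{(k)}(Z(x)+ir)$ and $\cC_r=\cC_r^{(0)}$. Let $\bP$ be the projection on positive frequencies.

\begin{theo}[\cite{Calderon,CMM}]\label{theo:CMM}
For $1<m<\infty$ the operators $\cC_r$, $r\ne0$, are uniformly bounded on $L^m(\R)$. They have strong limits $\cC_\pm$ as $r\to\pm0$, which satisfy
\[
\cC_+f-\cC_-f=f/Z_x,\qquad\|\cC_+f-\bP f\|_{L^m}\les\|\eta_x\|_{L^\infty}\|f\|_{L^m}.
\]
\end{theo}

Since $|Z(x')-Z(x)-ir|\approx|x'-x|+|r|$, the inequalities of H\"older and Young give
\begin{equation}\label{C:Lm}
\|\cC_r^{(k)}f\|_{L^\infty}\les|r|^{-k-\frac1m}\|f\|_{L^m}\quad(k\ge0),\qquad
\|\cC_r^{(1)}f\|_{L^m}\les|r|^{-1}\|f\|_{L^m}.
\end{equation}
Integration by parts gives, the second formula when $\eta$ and $f$ depend on time,
\begin{equation}\label{C:der}
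\big(\cC(fZ_x)\big)'=\cC f_x,\qquad \p_t\cC(fZ_x)=\cC(Z_xf_t-i\eta_tf_x).
\end{equation}

\begin{lemm}\label{lemm:Holder}
Let $\|\eta_x\|_{W^{1,\infty}}\le\eps\ll1$, $0<\beta<1$ and $1<m<\infty$. Then
\begin{equation}\label{C:Holder}
\|\cC_r^{(k)}f\|_{L^\infty}\les|r|^{\beta-k}\|f\|_{C^\beta}\quad(k=1,2),\qquad
\|\cC_+f-\bP f\|_{C^\beta}\les\eps\|f\|_{C^\beta\cap L^m}.
\end{equation}
Moreover, the $C^\beta$ norm of $\cC f$ on either side of $\Sigma$ is $\les\|f\|_{C^\beta\cap L^m}$.
\end{lemm}

\begin{proof}
Put $\wt f=f/Z_x$. For $k\ge1$ the integral of $Z_x(Z-\zeta)^{-k-1}$ vanishes, so
\[
\cC_r^{(k)}f(x)=\frac{k!}{2\pi i}\int_\R\frac{(\wt f(x')-\wt f(x))Z_x(x')}{(Z(x')-Z(x)-ir)^{k+1}}\,dx'.
\]
This gives the first bound. A function of $(x,r)$ with gradient $O(|r|^{\beta-1})$ is $\beta$-H\"older up to $r=0$. Together with \eqref{C:Lm}, this proves the last assertion.

For $k=1$ the kernel above is $(1+O(\eps))(x'-x-ir)^{-2}$, and $\|\wt f-f\|_{C^\beta}\les\eps\|f\|_{C^\beta}$. Hence the difference between $\cC_rf(x)$ and its counterpart for $\eta=0$ has gradient $O(\eps|r|^{\beta-1}\|f\|_{C^\beta})$. This bounds the H\"older seminorm of $\cC_+f-\bP f$. Its supremum is bounded by interpolation with Theorem \ref{theo:CMM}.
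\end{proof}

We recall some standard facts about $\cK$. For $f\in L^p\cap L^\infty(\Omega)$ with $1<p<2$, the function $\cK f$ is log-Lipschitz, tends to zero at infinity, and satisfies $\p_{\bar\zeta}\cK f=-\frac i2f1_\Omega$. With $p^*=2p/(2-p)$ and $1<m<\infty$,
\begin{equation}\label{K:std}
\|\cK f\|_{L^\infty}\les\|f\|_{L^p}^{p/2}\|f\|_{L^\infty}^{1-p/2},\qquad
\|\cK f\|_{L^{p^*}}\les\|f\|_{L^p},\qquad
\|\na\cK f\|_{L^m}\les\|f\|_{L^m}.
\end{equation}

\begin{lemm}\label{lemm:Lip}
Under the assumptions of Lemma \ref{lemm:Holder}, at depth $r_0>0$ we have
\[
|\na\cK f|\les\|f\|_{L^p(\Omega)}+\sup_{|r-r_0|\le1}\|f(\cdot,r)\|_{C^\beta}.
\]
\end{lemm}

\begin{proof}
We have $\cK f(Z(x)-ir_0)=-\int_0^\infty\cC_{r-r_0}[f(\cdot,r)](x)\,dr$. Differentiate in $x$, and use \eqref{C:Holder} for $|r-r_0|\le1$ and \eqref{C:Lm} with $m=p$ elsewhere. This bounds $(Z_x\p_\zeta+\overline{Z_x}\p_{\bar\zeta})\cK f$. Since $\p_{\bar\zeta}\cK f=-\frac i2f$, the lemma follows.
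\end{proof}

\subsection{The damped wave equation}
Let $p'=p/(p-1)$ and define $s$, $a$, $\ell$ by
\[
s=p^*+p'+\frac1\alpha,\qquad\frac1a=\frac1p+\frac1s,\qquad\frac1\ell=1+\frac1s-\frac1p .
\]
Then $1<a<p$ and $2<\ell<s$. We fix $\nu$ such that
\begin{equation}\label{nu}
0<\nu<\min\big\{p-1,\ \ell-2,\ 2(1-a/p)\big\},
\end{equation}
equip $Q$ with the measure $d\mu=(1+t)^\nu dt\,dx$, and set
\[
\|f\|_\cY=\|f\|_{L^p(\mu)}+\|f\|_{L^\infty_t(C^\alpha\cap L^s)(\R)}.
\]
Multiplication by functions in $L^\infty_tC^\alpha_x$ is bounded on $\cY$, and so is $\bP$.

We shall use two elementary facts. First, let $f$ have $\beta$-H\"older seminorm at most $1$ on $Q$, where $0<\beta\le1$. Then $|f|\ge\frac12|f(t,x)|$ within distance $(|f(t,x)|/2)^{1/\beta}$ of $(t,x)$. Consequently
\begin{equation}\label{embed}
\|f(t)\|_{L^{m+1/\beta}(\R)}^{m+1/\beta}+\|f(t)\|_{L^\infty(\R)}^{m+2/\beta}\les\int_t^\infty\!\!\int_\R|f|^m .
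\end{equation}
Second, writing $[\cdot]$ for H\"older seminorms, we have
\begin{equation}\label{timeHolder}
[\p_x\na\eta]_{C^\alpha(Q)}\les\sup_t\,[\na^2\eta(t)]_{C^\alpha(\R)}.
\end{equation}
To see this, normalize the right-hand side to $1$ and let $d=|t-t'|$. The difference quotient of $\na\eta$ in $x$ with step $d$ is within $O(d^\alpha)$ of $\p_x\na\eta$, and its time derivative is $O(d^{\alpha-1})$.

\begin{lemm}\label{lemm:eta}
If $\na\eta(0)\in L^p(\R)$ and $\|\na^2\eta\|_\cY\le\eps$, then
\[
\|\p_x\na\eta\|_{C^\alpha(Q)}+\|\na\eta\|_{L^{p^*}\cap L^s(\mu)}+\sup_t\|\na\eta(t)\|_{L^s}+\sup_t\,(1+t)^\gamma\|\na\eta(t)\|_{W^{1,\infty}(\R)}\les\eps .
\]
\end{lemm}

\begin{proof}
By Sobolev's inequality, $\na\eta$ differs from a constant by a function in $L^{p^*}(Q)$. The constant is zero, by \eqref{embed} at $t=0$ and the assumption on $\na\eta(0)$. Sobolev's inequality on $\{t>T\}$ now gives $\|\na\eta\|_{L^{p^*}(t>T)}\les\eps(1+T)^{-\nu/p}$. Summing over dyadic $T$ and using $p^*>p$, we obtain $\|\na\eta\|_{L^{p^*}(\mu)}\les\eps$. The remaining bounds follow by interpolation from \eqref{timeHolder} and from \eqref{embed}, applied to $\na\eta$ with $(m,\beta)=(p^*,1)$ and to $\p_x\na\eta$ with $(m,\beta)=(p,\alpha)$.
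\end{proof}

\begin{prop}\label{prop:linear}
For real $G\in\cY$ and $(\eta_0,\eta_1)$ as in \eqref{data}, the solution of $L\eta=G$ with these data satisfies $\|\na^2\eta\|_\cY\les\delta+\|G\|_\cY$. The affine map $G\mapsto\na^2\eta$ is continuous in $L^p(\mu)$.
\end{prop}

\begin{proof}
By \eqref{factor}, the equation is equivalent to $(\p_t+\lambda|D_x|)\chi=G$ for $\chi=\eta_t+\bar\lambda|D_x|\eta$. Here $|D_x|\eta=-b^{-1/2}\IM\chi$ and $\eta_t=\RE\chi-|D_x|\eta$. Thus
\begin{equation}\label{Duhamel}
\chi(t)=e^{-\lambda t|D_x|}\chi(0)+\int_0^te^{-\lambda(t-\tau)|D_x|}G(\tau)\,d\tau,\qquad\|\chi(0)\|_{W^{1,p}\cap C^{1,\alpha}}\les\delta .
\end{equation}
The entries of $\na^2\eta$ are combinations of $G$ and of the real and imaginary parts of $\chi_x$ and $|D_x|\chi$.

The $x$-derivative of the first term in \eqref{Duhamel} is $O(\delta(1+t)^{-1})$ in $L^p(\R)$. It is therefore $O(\delta)$ in $L^p(\mu)$, since $\nu<p-1$. Extend $G$ by zero to $t<0$. On the frequencies $\pm k>0$, the $x$-derivative of the second term is obtained from $G$ through the space-time multiplier $ik/(i\tau\pm\lambda k)$. These two symbols are homogeneous of degree zero and smooth on $\R^2\setminus\{0\}$. Such multipliers are bounded on $L^p(w)$ for every Muckenhoupt weight $w\in A_p$ \cite[Chapter V]{Stein}, and $(1+|t|)^\nu\in A_p$. Since $\bP$ is bounded on $L^p(\mu)$, the $L^p(\mu)$ statements follow.

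As $\RE\lambda=1$, the operator $e^{-\lambda t|D_x|}$ acts on the Littlewood--Paley block of frequency $2^n$ with $L^\infty$ norm $\les e^{-c't2^n}$, for some $c'>0$. Integrating this bound in \eqref{Duhamel}, we get $\sup_t[\na^2\eta(t)]_{C^\alpha}\les\delta+\|G\|_\cY$. By \eqref{timeHolder} and \eqref{embed}, the same bound holds for $\p_x\na\eta$ in $L^\infty_tL^s$. It then holds for $\eta_{tt}$ by the equation. The supremum norms follow by interpolation.
\end{proof}

\section{The flow behind the front}\label{sec:flow}

\subsection{Reformulation and linearization}
We first eliminate the pressure. Let $\delta_\Sigma$ denote the measure $dx$ on $\Sigma_t$.

\begin{lemm}\label{lemm:balance}
Let $\na\eta$ and $v$ be bounded and Lipschitz in space and time, with $\dv v=0$ in $\Omega_t$ and $v=V$ on $\Sigma_t$. There exists $q$ satisfying \eqref{Euler} and $q=\Psi$ on $\Sigma_t$ if and only if, in distributions,
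\begin{equation}\label{balance}
\p_t(\omega1_\Omega)+\dv(\omega u1_\Omega)=\Gamma\delta_\Sigma .
\end{equation}
\end{lemm}

\begin{proof}
Put $E=\p_tv+u\cdot\na v$. For a smooth divergence-free $v$ with trace $V$, we have $\curl E=\p_t\omega+u\cdot\na\omega$. On $\Sigma_t$, the chain rule gives
\[
E_1+\eta_xE_2=\p_t(V_1+\eta_xV_2)-\p_x\Big((1+\eta_t)V_2-\frac12|V|^2\Big)+(\eta_t-u\cdot N)\omega .
\]
Let $\varphi$ be a test function, let $q$ be any function with bounded spatial gradient, and write $\na^\perp=(-\p_y,\p_x)$. Integration by parts yields
\[
\iint_{\Omega}(E+\na q)\cdot\na^\perp\varphi=\iint_\Omega\omega(\p_t\varphi+u\cdot\na\varphi)+\iint\varphi\vert_\Sigma\,\big[\Gamma+\p_x(\Psi-q\vert_\Sigma)\big]dx\,dt .
\]
The boundary term is in divergence form. The identity therefore extends to Lipschitz $v$, by translating $v$ upward and mollifying. This proves that \eqref{balance} is necessary.

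Conversely, assume \eqref{balance}. Test functions supported in the interior give $\curl E=0$, so $E=-\na q$ for some $q$. General test functions then give $\p_x(\Psi-q\vert_\Sigma)=0$. It remains to add to $q$ a function of time.
\end{proof}

In complex notation, $\dv v=0$ and $\curl v=\omega$ read $\p_{\bar z}\bar v=-\frac i2\omega$. Given $\eta$ and a real function $\omega$, we define
\begin{equation}\label{def:W}
W=\cK\omega-\cC(\overline VZ_x)\quad\text{off }\Sigma_t,\qquad v=\overline W\quad\text{in }\Omega_t .
\end{equation}
Then $v$ is divergence-free with vorticity $\omega$. By the jump relation in Theorem \ref{theo:CMM}, it has trace $V$ as soon as $W=0$ in $\Omega_t^+$.

Suppose that $\omega$ satisfies \eqref{balance} with some flux $\wt\Gamma$ in place of $\Gamma$. We convolve that equation with $(2\pi iz)^{-1}$ and use \eqref{C:der}. Off $\Sigma_t$, this gives
\begin{gather}
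(\p_t-\p_y)W=-\p_x\cK(\omega v_1)-\p_y\cK(\omega v_2)-\cC F,\label{eq:W}\\
F:=\wt\Gamma+Z_x\overline V_t-i(1+\eta_t)\overline V_x .\label{def:F}
\end{gather}
In $\Omega^+_t$ all terms are holomorphic, and \eqref{eq:W} becomes
\begin{equation}\label{eq:W+}
(\p_t-\p_y)W=\cS(\omega v)-\cC F .
\end{equation}
We shall require that the right-hand side have zero imaginary part on the front:
\begin{equation}\label{front}
\IM\big(\cC_+F-\cS_+(\omega v)\big)=0,\qquad\cS_+f:=\cS f\vert_{\Sigma_t}.
\end{equation}

To linearize, take $\sU=0$ and $\wt\Gamma=\Gamma$. Then $j=1+\theta\eta_t$. Since $b\theta=1-\theta$, we find to first order
\[
V=-b\eta_x+i(1-\theta)\eta_t,\qquad\Psi=2(1-\theta)\eta_t,\qquad\Gamma=b(1-\theta)\eta_{xt}.
\]
The linear part of $F$ is therefore
\[
F_0\eta=-i(1-\theta)\big(\eta_{tt}-2i\eta_{xt}-\theta^{-1}\eta_{xx}\big).
\]
On positive frequencies $-i\p_x=|D_x|$, and $2\RE\bP f=f$ for real $f$. Hence
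\begin{equation}\label{F0}
\IM\bP F_0\eta=-\frac{1-\theta}2L\eta .
\end{equation}
It follows that \eqref{front} is equivalent to $L\eta=\cR[\omega v]$, where
\begin{equation}\label{def:R}
\cR[f]=\frac2{1-\theta}\IM\Big\{(\cC_+-\bP)F+\bP(F-F_0\eta)-\cS_+f\Big\}.
\end{equation}

\subsection{Boundedness}
We now view $\omega$ as a function of $(t,x,r)$, and set
\[
\|\omega\|_\cX=\sup_t\|\omega(t)\|_{L^p\cap L^\infty}+\sup_{r\ge0}\,(1+r)^{-\frac\nu p}\|\omega(\cdot,\cdot,r)\|_{L^p(\mu)}+\sup_{t\ge0,\ r\le3}\|\omega(t,\cdot,r)\|_{C^{\alpha/2}}.
\]
Let $\eps\ge\delta$ and $M\ge1$, with $M\eps$ small. Let $\cZ$ be the set of real pairs $(\eta,\omega)\in C^1(\overline Q)\times C(\overline Q\times[0,\infty))$ such that
\[
(\eta,\eta_t)\vert_{t=0}=(\eta_0,\eta_1),\qquad\|\na^2\eta\|_\cY\le\eps,\qquad\|\omega\|_\cX\le M\eps .
\]
In this subsection we fix $(\eta,\omega)\in\cZ$. {\it Implicit constants do not depend on $M$.}

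The trace $\sU^\eta(t,x)=\sU(t,x,\eta)$ is supported in a fixed compact set and is $O(\delta)$ in $W^{2,\infty}(Q)$. The functions $V$, $\Psi$ and $j-1$ are smooth functions of $(\na\eta,\sU^\eta)$ that vanish at the origin. The function $g=\Gamma/j$ is linear in $(\p_x\na\eta,\na\sU^\eta)$, with coefficients that are smooth in $(\na\eta,\sU^\eta)$. By Lemma \ref{lemm:eta}, $V$ and $\Psi$ obey the same bounds as $\na\eta$, and
\begin{equation}\label{est:g}
\|\na(V,\Psi)\|_\cY+\|g\|_\cY+\|g\|_{C^\alpha(Q)}+\sup_t\,(1+t)^\gamma\|g(t)\|_{L^\infty}\les\eps .
\end{equation}

\begin{prop}\label{prop:v}
The velocity \eqref{def:W} is continuous. It is log-Lipschitz in space with constant $\les M\eps$, and
\[
\|v\|_{L^\infty}+\|\na v\|_{L^\infty(r\le2)}+\sup_{r\ge0}\,(1+r)^{-\frac\nu s}\|v(\cdot,\cdot,r)\|_{L^s(\mu)}\les M\eps .
\]
\end{prop}

\begin{proof}
By Lemma \ref{lemm:Holder} and \eqref{C:der}, the term $\cC(\overline VZ_x)$ is $O(\eps)$ in $W^{1,\infty}(\Omega_t)$. By Theorem \ref{theo:CMM}, it is $O(\eps)$ in $L^s(\mu)$ at every depth. For $\cK\omega$, the pointwise bounds follow from \eqref{K:std} and Lemma \ref{lemm:Lip}. Both terms are continuous in time, because the densities are continuous and the tails of the integrals are uniformly small.

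It remains to bound $\cK\omega$ in $L^s(\mu)$. In the variables $(x,r)$ we have $|\cK\omega|\les(K_0+K_1)*|\omega|$, where $K_0$ and $K_1$ are the restrictions of $(x^2+r^2)^{-1/2}$ to the unit disc and to its complement. By interpolation, $\|\omega(\cdot,\cdot,r)\|_{L^s(\mu)}\le M\eps(1+r)^{\nu/s}$. Minkowski's inequality gives the same bound, up to a constant, for $K_0*|\omega|$. For $K_1$, H\"older's inequality with three factors gives
\[
(K_1*|\omega|)^s\le\|K_1\|_{L^\ell}^{s-\ell}\,\|\omega(t)\|_{L^p}^{s-p}\;K_1^\ell*|\omega|^p .
\]
The integral of the right-hand side against $\mu$ at depth $r$ is
\[
\les(M\eps)^s(1+r)^\nu\iint K_1(x',r')^\ell(1+|r'|)^\nu\,dx'dr'.
\]
The last integral is finite because $\nu<\ell-2$.
\end{proof}

In the coordinates $(x,r)$, the particles of $u=v-e_2$ move with the velocity
\[
B=(v_1,\ 1+\eta_t+\eta_xv_1-v_2).
\]
This field is divergence-free, and $\frac78\le B_2\le\frac98$. Let $\wt\omega$ be the function that is constant along its trajectories, equal to $\omega_0$ at $t=0$, and equal to $g$ at $r=0$. Then $\wt\omega$ satisfies \eqref{balance} with the flux
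\begin{equation}\label{def:flux}
\wt\Gamma=gB_2\vert_{r=0}.
\end{equation}

\begin{prop}\label{prop:omega}
We have $\|\wt\omega\|_\cX+\|\wt\omega\|_{C^\alpha(r\le2)}\les\eps$. For each $D$, the function $\wt\omega$ has a modulus of continuity on $\{r\le D\}$ that is uniform over $\cZ$. For each $T$, it is H\"older continuous on $\{t\le T\}$ with some positive exponent.
\end{prop}

\begin{proof}
For $t<0$, set $B=(0,1)$ and $g(t,x)=\omega_0(x,-t)$, where the second argument of $\omega_0$ is the depth. By compatibility and \eqref{est:g}, the extended $g$ is $O(\eps)$ in $C^\alpha(\R^2)$ and in $L^p((1+t_+)^\nu dt\,dx)$. The particle at $(t,x,r)$ entered through a point $(\tau,x',0)$ with $t-2r\le\tau\le t$, and $\wt\omega(t,x,r)=g(\tau,x')$.

The field $(1,B)$ is divergence-free in $(t,x,r)$. Hence the trajectories carry the measure $B_2\,d\tau\,dx'$ on $\{r=0\}$ to $dx\,dr$ at each fixed time, and to $B_2\,dt\,dx$ at each fixed depth. For log-Lipschitz fields this follows by mollification. Since $1+t\le(1+\tau_+)(1+2r)$, we obtain the bounds for the first two terms of $\|\wt\omega\|_\cX$.

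Consider two points of depth at most $D$, at a distance $d\le1$ from each other. Their backward trajectories stay at depth at most $D$ and last for a time at most $2D$. By Osgood's lemma, they remain within $C_Dd^{\exp(-CM\eps D)}$ of each other. When the first reaches $r=0$, the second does so within twice this amount of time, because $B_2\ge\frac78$. So the entry points obey the same bound, up to a constant. This gives the modulus of continuity and, for $D=3$, the $C^{\alpha/2}$ bound. On $\{r\le2\}$ the field $B$ is Lipschitz in space, and there is no loss of exponent. On $\{t\le T\}$ the argument applies with $T$ in place of $D$, because $B$ is constant for $t<0$.
\end{proof}

We come to the estimate for the wake.

\begin{prop}\label{prop:R}
Let $F$ be given by \eqref{def:F} and \eqref{def:flux}, and let $f=\wt\omega v$. Then $\cS f$ is bounded in $C^\alpha(\Omega_t^+)$, uniformly in $t$ and over $\cZ$, and
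\[
\|F\|_\cY\les\eps,\qquad\|\cR[f]\|_\cY\les\delta+M\eps^2 .
\]
\end{prop}

\begin{proof}
{\it Step 1.} Each term of $F-F_0\eta$ either contains a factor $\na\sU^\eta$, or is the product of $\na^2\eta$ with a function that is $O(M\eps)$ in $L^\infty_tW^{1,\infty}_x$. Hence $\|F-F_0\eta\|_\cY\les\delta+M\eps^2$ and $\|F\|_\cY\les\eps$. By Theorem \ref{theo:CMM} and Lemma \ref{lemm:Holder}, $\|(\cC_+-\bP)F\|_\cY\les\eps^2$.

{\it Step 2.} By Propositions \ref{prop:v} and \ref{prop:omega}, after dividing $f$ by $M\eps^2$ we have
\begin{equation}\label{est:f}
\sup_{t,\ r\le1}\|f(t,\cdot,r)\|_{C^\alpha}\les1,\qquad\sup_t\|f(t)\|_{L^p}\les1,\qquad\|f(\cdot,\cdot,r)\|_{L^a(\mu)}\les(1+r)^{\nu/a}.
\end{equation}
We must show that $\|\cS_+f\|_\cY\les1$. At height $\sigma\ge0$ above the front,
\[
\cS f(Z+i\sigma)=\int_0^\infty\cC^{(1)}_{r+\sigma}[f(t,\cdot,r)]\,dr .
\]
We use \eqref{C:Holder} for $r\le1$ and \eqref{C:Lm} for $r\ge1$. This gives $|\cS f|\les1$ and $|(\cS f)'|\les\sigma^{\alpha-1}$, and hence the $C^\alpha$ bound.

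Write $\cS_+f=\sum_{n\in\mathbb Z}S_n$, where $S_n$ is the integral over $2^n\le r\le2^{n+1}$. From \eqref{C:Lm}, \eqref{C:Holder}, \eqref{est:f} and H\"older's inequality in $r$, we get
\[
\|S_n\|_{L^\infty}\les\begin{cases}2^{n\alpha},&n<0,\\2^{-2n/p},&n\ge0,\end{cases}\qquad
\|S_n(t)\|_{L^p(\R)}\les2^{-n/p},\qquad\|S_n\|_{L^a(\mu)}\les(1+2^n)^{\nu/a}.
\]
Interpolating the first bound with each of the other two yields
\[
\|S_n(t)\|_{L^s}\les\begin{cases}2^{n(\alpha(s-p)-1)/s},&n<0,\\2^{-n/s},&n\ge0,\end{cases}\qquad
\|S_n\|_{L^p(\mu)}\les\begin{cases}2^{n\alpha(1-a/p)},&n<0,\\2^{n(\nu-2(1-a/p))/p},&n\ge0.\end{cases}
\]
Both series converge, by \eqref{nu} and because $s>p+1/\alpha$.
\end{proof}

\section{Proof of Theorem \ref{theo:main}}\label{sec:proof}

\subsection{Existence}
{\it Step 1: the fixed point.} For $(\eta,\omega)\in\cZ$, define $v$ and $\wt\omega$ as above. Let $\wt\eta$ solve $L\wt\eta=\cR[\wt\omega v]$ with data $(\eta_0,\eta_1)$. By Propositions \ref{prop:linear}, \ref{prop:omega} and \ref{prop:R}, there is $C_0\ge1$, independent of $M$, such that
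\[
\|\wt\omega\|_\cX\le C_0\eps,\qquad\|\na^2\wt\eta\|_\cY\le C_0(\delta+M\eps^2).
\]
We take $M=C_0$, $\eps=2C_0\delta$ and $\delta_0$ small. Then $\mathcal T(\eta,\omega)=(\wt\eta,\wt\omega)$ maps $\cZ$ into itself.

We give $\cZ$ the topology of $C^1_{\rm loc}\times C_{\rm loc}$. The set $\cZ$ is closed and convex. It contains the pair formed by the solution of $L\eta=0$ and $\omega=0$. The image $\mathcal T(\cZ)$ is relatively compact by the Arzel\`a--Ascoli theorem and Proposition \ref{prop:omega}.

To check continuity, let $(\eta_n,\omega_n)\to(\eta,\omega)$ in $\cZ$. Then $\na^2\eta_n$ converges weak-$*$ in $L^\infty$, and $g_n$ converges locally uniformly by \eqref{est:g}. The integrals in \eqref{def:W} have uniformly small tails, and the $v_n$ are equicontinuous in space. So $v_n\to v$ locally uniformly. By Osgood's lemma the trajectories converge, and hence $\wt\omega_n\to\wt\omega$ locally uniformly. Next, $F_n$ is affine in $\na^2\eta_n$ with locally uniformly convergent coefficients, so $F_n\to F$ weak-$*$. At each fixed height $\sigma>0$, the functions $\cC F_n$ and $\cS(\wt\omega_nv_n)$ therefore converge in distributions on $Q$. They differ from their traces by $O(\sigma^\alpha)$, uniformly in $n$. Hence the remainders \eqref{def:R} converge weakly in $L^p(\mu)$. By Proposition \ref{prop:linear} and compactness, $\wt\eta_n\to\wt\eta$.

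The Schauder--Tychonoff theorem now provides a fixed point $(\eta,\omega)$. It satisfies \eqref{eq:W} and \eqref{front}. From here on $M\eps\approx\eps\approx\delta$.

{\it Step 2: the velocity on the front.} For almost every $t$, the function $\cS(\omega v)-\cC F$ is bounded and holomorphic in $\Omega_t^+$, and continuous up to $\Sigma_t$. By \eqref{front} it is real on $\Sigma_t$. The Phragm\'en--Lindel\"of principle shows that its imaginary part vanishes, so it is constant. It tends to zero with the height, so it is zero. By \eqref{eq:W+}, $(\p_t-\p_y)W=0$ in $\Omega_t^+$.

At $t=0$, compatibility shows that $W-\bar v_01_{\Omega_0}$ is continuous across $\Sigma_0$. It is bounded, holomorphic off $\Sigma_0$, and tends to zero at $i\infty$. So it vanishes by Liouville's theorem. Since $\eta_t>-1$, the backward characteristics of $\p_t-\p_y$ remain ahead of the front. Therefore $W=0$ in $\Omega_t^+$ for all $t$. It follows that $v(0)=v_0$ and that $v=V$ on $\Sigma_t$. Then $B_2\vert_{r=0}=j$ and $\wt\Gamma=\Gamma$, so \eqref{balance} holds.

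{\it Step 3: regularity.} Fix $T$. On $\{t\le T\}$ the functions $\omega$ and $\omega v$ are H\"older continuous. By Lemmas \ref{lemm:Holder} and \ref{lemm:Lip} and by \eqref{eq:W}, the velocity $v$ is Lipschitz in space and time. Lemma \ref{lemm:balance} provides $q$, with bounded gradient, such that \eqref{Euler} and \eqref{RH} hold.

For fixed $t$, extend the trace of $v$ to $\Omega_t$ by $(x,r)\mapsto V(t+r,x)$. This extension is $O(\delta)$ in $L^{p^*}$, and its gradient is $O(\delta)$ in $L^p\cap L^\infty$. The function $f=\overline{v-V(t+r,x)}\,1_{\Omega_t}$ is bounded and Lipschitz, and $\p_{\bar z}f$ is $O(\delta)$ in $L^p\cap L^\infty$. By Liouville's theorem, $f=2i\cK(\p_{\bar z}f)$. Thus \eqref{K:std} gives
\begin{equation}\label{est:v}
\sup_{t\ge0}\big(\|v(t)\|_{L^{p^*}}+\|\na v(t)\|_{L^2}\big)\les\delta .
\end{equation}

Let $m=3s$. Since $\|\cC_{-r}F\|_{L^s}\les\delta$ and $\|\cC_{-r}F\|_{L^\infty}\les\delta(1+r)^{-1/s}$, we have $\cC F\in L^m(\Omega_t)$. By \eqref{eq:W} and \eqref{K:std}, it follows that
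\[
\na q=-(\p_t-\p_y)v-v\cdot\na v\in L^m(\Omega_t).
\]
We also have $\Delta q=-\dv(v\cdot\na v)$. In the variables $(x,r)$, the function $\wt q=q-\Psi(t+r,x)$ therefore vanishes at $r=0$ and solves $\Delta\wt q=\dv(\mathsf A\na\wt q+G)$. Here $\|\mathsf A\|_{L^\infty}\les\delta$, and $G$ is bounded in $L^2\cap L^m$ for $t\le T$. The operator $\na\Delta_{\rm Dir}^{-1}\dv$ of the half-plane is bounded on $L^2$ and on $L^m$. So $\na\wt q$ is the fixed point of a map that is a contraction both on $L^m$ and on $L^2\cap L^m$. Hence $\na q$ is bounded in $L^2$, and $(\eta,v,q)$ is a regular front.

{\it Step 4: the sign of the pressure.} We have $\Delta q=2\det\na v$. We use Wente's inequality \cite{Wente}: if $v\in H^1$ on the unit disc and $q_0\in H^1_0$ solves $\Delta q_0=\det\na v$, then $\|q_0\|_{L^\infty}\le C\|\na v\|_{L^2}^2$. The equation and the Dirichlet integrals are conformally invariant, so we may map $\Omega_t$ onto the disc. The harmonic part of $q$ is bounded by the maximum principle. Thus, by \eqref{est:v},
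\[
\|q(t)\|_{L^\infty}\le\|\Psi(t)\|_{L^\infty}+C\|\na v(t)\|_{L^2}^2\les\delta .
\]
This completes the proof of \eqref{main:bound} and shows that $\Pi_*+q>0$. Finally, $|\eta|\les\delta(1+t)$, so $\Omega_t^+$ lies in the region where $(\varrho,U)$ solves the gas equations, and $\varrho<1$ there. By \eqref{RH0} we have a weak solution of \eqref{system}.

\subsection{Uniqueness}
Let $(\eta^1,v^1,q^1)$ be the solution just constructed, and let $(\eta^2,v^2,q^2)$ be any regular front with the same data. It suffices to show that if they agree up to some time, then they agree slightly longer. We shift that time to $0$. On a short interval we have $\|\na\eta^2\|_{L^\infty}\les\delta$. We write $K$ for constants that may depend on the two solutions and on $\delta$.

{\it Step 1: the front equation in Jacobian form.} Consider either solution, and let $h(z)=(\zeta-z)^{-2}$ with $\zeta\in\Omega_t^+$. By Stokes' theorem,
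\[
\int_{\Omega_t}\omega h+\int_\R\overline VZ_x\,h(Z)\,dx=0 .
\]
We apply $\p_t-i\p_\zeta$ and use \eqref{balance}. As in \eqref{eq:W+}, we obtain $\int_{\Omega_t}\omega vh'+\int Fh(Z)\,dx=0$, where $F$ is defined with $\wt\Gamma=\Gamma$. Next,
\[
d(hv\,d\bar v)=-(\omega vh'+2ih\det\na v)\,dx\wedge dy .
\]
A second application of Stokes' theorem gives, for almost every $t$ and all such $\zeta$,
\begin{equation}\label{Jacobian}
\int_\R H\,h(Z)\,dx=2i\int_{\Omega_t}hJ,\qquad H:=F+V\overline V_x,\quad J:=\det\na v .
\end{equation}
Here $H\in L^2(\R)$ and $J\in L^1\cap L^\infty$. Integrating in $\zeta$ from $i\infty$, we see that \eqref{Jacobian} holds for $h=(\zeta-z)^{-1}$. We superpose these functions along $\zeta=Z(x')+i\sigma$ and let $\sigma\to0$. Thus \eqref{Jacobian} holds for
\[
h(z)=-\cC(\varphi Z_x)(z)=\frac1{2\pi i}\int_\R\varphi'(x')\log\big(Z(x')-z\big)\,dx',\qquad\varphi\in C_c^\infty(\R).
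\]

{\it Step 2: the difference of the fronts.} Set $\xi=\eta^1-\eta^2$. It belongs to $H^2$ in $(t,x)$ and has zero Cauchy data. On $\Omega^1_t\cap\Omega^2_t$ set $w=v^1-v^2$. Then $w(t)\in L^2$, since $w(0)=0$ and its space and time derivatives are bounded in $L^2$. Let $\wt w$ be the difference of $v^1$ and $v^2$ at equal values of $(x,r)$. Then
\begin{equation}\label{wtw}
\|\wt w\|_{L^2}\le\|w\|_{L^2}+K\|\xi\|_{L^\infty},\qquad|\wt w(\cdot,0)|\le K(|\xi|+|\na\xi|).
\end{equation}
For $\Lambda\ge1$, put $\|\varphi\|_\Lambda=\|\varphi'\|_{L^2}+\Lambda\|\varphi\|_{L^2}$, and let $\|\cdot\|_*$ be the dual norm. Take a real $\varphi$ with $\|\varphi\|_\Lambda\le1$. Let $h^1(x,r)$ and $h^2(x,r)$ be the corresponding test functions for the two fronts. Subtracting the two identities \eqref{Jacobian} gives
\begin{equation}\label{difference}
\int_{r=0}(H^1-H^2)h^2=-\int_{r=0}H^1(h^1-h^2)+2i\iint(h^1-h^2)J^1+2i\iint h^2(J^1-J^2).
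\end{equation}
By Theorem \ref{theo:CMM}, \eqref{C:Lm} and \eqref{C:der},
\[
\|h^2(\cdot,0)-(1-\bP)\varphi\|_\Lambda\les\delta,\qquad\|\na h^2(\cdot,r)\|_{L^2(\R)}\les\min\{1,r^{-1}\}.
\]
The logarithmic formula for $h$ gives
\[
|h^1-h^2|(x,r)\les\int_\R|\varphi'(x')|\frac{|\xi(x')-\xi(x)|}{|x'-x|}\,dx'.
\]
By the inequalities of Cauchy--Schwarz and Hardy, the right-hand side is $\les\|\xi\|_{\dot H^{1/2}}$ in $L^2(\R)$ and $\les\|\xi_x\|_{L^2}$ in $L^\infty(\R)$. Since $\|J^1\|_{L^1}\les\delta^2$, the first two terms on the right of \eqref{difference} are
\[
\les\|H^1\|_{L^2}\|\xi\|_{\dot H^{1/2}}+\delta^2\|\xi_x\|_{L^2}.
\]

For the third term, let $\{f,k\}=f_xk_r-f_rk_x$. Then $J^1-J^2=-\{\wt w_1,v_2^1\}+\{\wt w_2,v_1^2\}$, and
\[
\iint h\{f,k\}=-\iint f\{h,k\}+\int_{r=0}hfk_x .
\]
So this term is at most $K\|\wt w\|_{L^2}+K\Lambda^{-1}\|\wt w(\cdot,0)\|_{L^2}$.

On the left of \eqref{difference}, the structure of $H$ and the fact that $\sU\in C^2$ give
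\[
H^1-H^2=F_0\xi+\mathsf a\cdot\na^2\xi+\mathsf e,\qquad|\mathsf a|\les\delta,\quad|\p_x\mathsf a|\le K,\quad|\mathsf e|\le K(|\xi|+|\na\xi|).
\]
We fix $\Lambda$ so large that all the factors $K\Lambda^{-1}$ are at most $\delta$. In particular $\|\mathsf ah^2(\cdot,0)\|_\Lambda\les\delta$. By \eqref{F0},
\[
\IM\int F_0\xi\,(1-\bP)\varphi=-\frac{1-\theta}2\int\varphi\,L\xi .
\]
We take the supremum over $\varphi$, and use \eqref{wtw} and $\|\xi\|_{L^\infty}^2\le\|\xi\|_{L^2}\|\xi_x\|_{L^2}$. We arrive at
\begin{equation}\label{Lxi}
\|L\xi\|_*\le C\delta\big(\|\na^2\xi\|_*+\|\na\xi\|_{L^2}\big)+C\|H^1\|_{L^2}\|\xi\|_{\dot H^{1/2}}+K\big(\|\xi\|_{L^2}+\|w\|_{L^2}\big).
\end{equation}
Since $\|\na^2\xi\|_*\les\|L\xi\|_*+\|\na\xi\|_{L^2}$, the term $\|\na^2\xi\|_*$ can be absorbed.

Let $D(t)=\int_0^t\|\na\xi\|_{L^2}^2$ and $t\le\Lambda^{-1}$. At frequency $k$, the kernel in \eqref{Duhamel} has $L^1(0,t)$ norm at most $2/(|k|+\Lambda)$. By Plancherel's theorem, $D(t)\les\int_0^t\|L\xi\|_*^2$, uniformly in $\Lambda$. Moreover, $\|\xi(t)\|_{H^{1/2}}^2\les D(t)$, and the space-time $L^2$ norm of $H^1$ is $\les\delta$. For small $\delta$, \eqref{Lxi} therefore implies
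\begin{equation}\label{D}
D(t)\le K\int_0^t\big(D+\|w\|_{L^2}^2\big).
\end{equation}

{\it Step 3: the difference of the velocities.} In $\Omega^1_t\cap\Omega^2_t$ we have
\[
\p_tw+u^1\cdot\na w+\na(q^1-q^2)=-w\cdot\na v^2 .
\]
On the boundary $y=\min\{\eta^1,\eta^2\}$, \eqref{RH} and the Lipschitz bounds give $|w|+|q^1-q^2|\le K(|\xi|+|\na\xi|)$. We multiply the equation by $w$ and integrate. The pressure term reduces to a boundary integral. Indeed, $q^1-q^2$ is the sum of an $H^1$ function and a function with zero trace and gradient in $L^2$, and the latter gradient is orthogonal to $w$. Hence
\[
\|w(t)\|_{L^2}^2\le KD(t)+K\int_0^t\|w\|_{L^2}^2 .
\]
Together with \eqref{D} and Gr\"onwall's lemma, this gives $\xi=0$ and $w=0$ on a short interval. Then $q^1=q^2$ by \eqref{Euler} and \eqref{RH}. Part 1) is proved.

\subsection{Decay}
The bound for $\na\eta$ in \eqref{main:decay} is contained in Lemma \ref{lemm:eta}. A particle at depth $r\le3t/4$ at time $t$ entered after time $t/7$. By \eqref{est:g}, $|\omega|\les\delta(1+t)^{-\gamma}$ there. By \eqref{K:std}, the contribution of this part of $\omega$ to $v$ decays algebraically. At depth at most $t/2$, the rest of $\omega$ contributes $O(\delta t^{1-2/p})$, by H\"older's inequality. Finally, $|\cC(\overline VZ_x)|\les\|V(t)\|_{C^\alpha\cap L^{2s}}$, which decays algebraically by Lemma \ref{lemm:eta} and interpolation. This proves part 2).

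For part 3) we test the conservation laws against holomorphic functions, as in Richardson's method of moments \cite{Richardson}. Under the additional assumptions, $\eta(t)\in L^s\cap W^{1,\infty}$ for each $t$. Set $A=\cC(\eta Z_x)$ in $\Omega_t^+$. By \eqref{C:der}, $A_t=\cC\eta_t$ and $A'=\cC\eta_x$.

Where $\sU^\eta=0$, we have $j=1+\theta\eta_t$ and $j(v+ib)=(q+b)N$. Therefore, on $\Sigma_t$,
\[
v\cdot N=(1-\theta)\eta_t+E_0,\qquad jv-qN=-b\eta_x-i(1-\theta)\eta_t+E_1,
\]
where $E_0$ and $E_1$ are $O(\delta)$ and supported in a fixed compact subset of $\overline Q$. For $h(z)=(2\pi i(\zeta-z))^{-1}$, equation \eqref{Euler} gives
\[
\int_{\Omega_t}vh'=\int(v\cdot N)h(Z)\,dx,\qquad
\frac d{dt}\int_{\Omega_t}vh'=\int_{\Omega_t}v(v-i)h''+\int(jv-qN)h'(Z)\,dx .
\]
The integrations by parts are justified because $v\in L^{p^*}\cap W^{1,\infty}$ and $q\in L^\infty$. In other words,
\[
(1-\theta)A_t=-\cS v-\cC E_0,\qquad
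\p_t\cS v=2i(\cS v)'-bA''-\big(\cS(v^2)\big)'+\big(\cC(E_1+iE_0)\big)'.
\]
We have $\lambda+\bar\lambda=2$ and $(1-\theta)|\lambda|^2=b$. Hence $Y=\cS v+i\bar\lambda(1-\theta)A'$ satisfies
\begin{equation}\label{eq:Y}
(\p_t-i\lambda\p_\zeta)Y=-\big(\cS(v^2)\big)'+\big(\cC(E_1+i(1-\bar\lambda)E_0)\big)' .
\end{equation}
The same holds with $\lambda$ and $\bar\lambda$ exchanged.

Since $p<4/3$, we have $2<p^*<4$. Choose $\vartheta>0$ so small that $m=p^*/(2-\vartheta)<2$. We write $|v|^2=|v|^\vartheta|v|^{2-\vartheta}$, and split the integral at depth $\tau/2$. By \eqref{est:v} and \eqref{main:decay}, at time $\tau$ and height $\sigma\ge1$,
\[
\big|\big(\cS(v^2)\big)'\big|\les\delta^2(1+\tau)^{-\gamma\vartheta}\sigma^{-1-\frac2m}+\delta^2(\sigma+\tau)^{-1-\frac2m}\les\delta^2(1+\tau)^{-\beta}\sigma^{-2-2\beta}
\]
for some $\beta\in(0,\frac14]$.

Let $\zeta$ have height $\sigma\ge1$ at time $t$. At time $\tau\le t$, the characteristic $\zeta+i\lambda(t-\tau)$ has height comparable to $\sigma+t-\tau$. We integrate \eqref{eq:Y} along it. The terms $E_0$ and $E_1$ contribute $O(\delta(\sigma+t)^{-2})$. Since $v_0$ and $\eta_0$ are $O(\delta)$ in $L^p$, the initial value contributes $O(\delta(\sigma+t)^{-2/p})$. Using $1+t\le(1+\tau)(\sigma+t-\tau)$ for the remaining term, we obtain
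\[
|Y(t,Z+i\sigma)|\les\delta(1+t)^{-\beta}\sigma^{-1-\beta},\qquad\sigma\ge1 .
\]
Subtracting the two versions of $Y$ gives the same bound for $A'$. For $\sigma\le1$, we have $|A'|\les\|\eta_x(t)\|_{C^\alpha\cap L^{2s}}\les\delta(1+t)^{-\gamma}$. Since $A$ tends to zero with the height, integration in $\sigma$ yields $\|\cC_+(\eta Z_x)\|_{L^\infty}\les\delta(1+t)^{-\gamma}$.

It remains to recover $\eta$. By the Plemelj formula,
\[
\RE\cC_+(\eta Z_x)(x)=\frac{\eta(x)}2+\frac1{2\pi}\int_\R\frac{\eta_x(x')(x'-x)-\eta(x')+\eta(x)}{|Z(x')-Z(x)|^2}\,\eta(x')\,dx'.
\]
The kernel is $O(\delta)$ for $|x'-x|\le1$. Elsewhere it is bounded by
\[
|\eta_x(x')||x'-x|^{-1}+\|\eta_x\|_{L^s}|x'-x|^{-1-1/s}.
\]
So its $L^1$ norm in $x'$ is $O(\delta)$, uniformly in $x$ and $t$. It follows that $\|\eta(t)\|_{L^\infty}\le4\|\cC_+(\eta Z_x)\|_{L^\infty}$. This completes the proof of Theorem \ref{theo:main}.\qed

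\end{document}
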